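\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Cov}{\mathrm{Cov}}

\title[Interfacial wetting for the Potts model]{Interfacial wetting for the Potts model:\\ Antonov's rule and the disordered layer\\ for every number of colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface between two ordered phases of the $q$-state Potts model on $\bbZ^d$ at the transition point. This interface has long been predicted to be wetted by the disordered phase, so that the order--order and order--disorder surface tensions should satisfy Antonov's rule
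$$\tau_{12}=2\tau_{1f}.$$
The inequality $\tau_{12}\ge 2\tau_{1f}$ dates from 1988, but in dimension $d\ge3$ equality was known only for very large $q$. We prove it for all integers $q\ge2$ and $d\ge2$. We also exhibit the wetting layer: along a typical vertical line, the gap between the two ordered clusters diverges with the size of the system, and the configuration seen inside the gap converges to the disordered Gibbs state. The proof adapts a rewriting of the partition function introduced by Lacoin for the Solid-on-Solid wetting problem. It uses neither expansions nor planarity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: an interface wetted by a third phase}

Place the $q$-state Potts model in a large box, and give color $1$ to the lower half of the boundary and color $2$ to the upper half. At low temperature two ordered phases fill the box and meet along a thin interface. At the transition temperature, if the transition is of first order, the disordered phase is stable as well. The system then has a second option: it can insert a disordered layer between the ordered phases, and pay for two order--disorder interfaces instead of one order--order interface.

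\medskip

The prediction is that it always does so. This is called complete, or perfect, interfacial wetting. Its thermodynamic expression is Antonov's rule $\tau_{12}=2\tau_{1f}$, where $\tau_{12}$ and $\tau_{1f}$ are the free energies per unit area of the two kinds of interfaces.

\medskip

The inequality $\tau_{12}\le2\tau_{1f}$ looks obvious, since the second option is available. It is nevertheless the half which has resisted. To implement this option one must know that two order--disorder interfaces can be stacked at no extra cost, and this has been checked only where the phases and their interfaces can be described in detail.

\subsection{The interfacial wetting problem for the Potts model}

The phenomenon was studied by simulations and expansions in \cite{SH,DS,BL}. The case $q=d=3$ has received particular attention because of its relation with the deconfinement transition of gauge theory \cite{FrP}.

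\medskip

The inequality $\tau_{12}\ge2\tau_{1f}$ was proved by De Coninck, Messager, Miracle-Sol\'e and Ruiz \cite{DMMR} for even $q$, and by Schonmann \cite{Sch} for all $q$. Equality was then obtained by Messager, Miracle-Sol\'e, Ruiz and Shlosman \cite{MMRS} for sufficiently large $q$, by means of contour expansions. In the plane, Dober, Glazman and Ott \cite{DGO} have recently established wetting for all $q>4$, with a Brownian scaling limit for the boundaries of the layer. For $d\ge3$ we are not aware of any proof outside the large $q$ regime.

\medskip

We obtain the following results for all $q\ge2$ and $d\ge2$.
\begin{itemize}
\item[(A)] Antonov's rule holds at the transition point.
\item[(B)] The two ordered phases are separated by a layer of diverging thickness, in which the configuration is locally that of the disordered phase.
\end{itemize}

Our starting point is Lacoin's work on the Solid-on-Solid model \cite[Section 3]{La}. There, a surface constrained to stay above a wall is rewritten as an unconstrained surface which pays a non-negative penalty, equal to a free energy of the hidden part of the system. The penalty is bounded from below by a sum of local contributions, and the free energy is found by placing the surface far from the wall. We follow these steps, with the second ordered phase in the role of the wall.

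\medskip

We borrow three other ideas. Differentiating in the coupling across a plane, in order to detect which phase lies along it, goes back to Fr\"ohlich and Pfister \cite{FP}. The fact that an explored random cluster acts as a free wall on the rest of the system was used for entropic repulsion by Chen, Gheissari and Lubetzky \cite{CGL}. Finally, \eqref{graham} below is a version of Graham's inequality \cite{Gra}.

\section{Model and results}

\subsection{The Potts model on $\bbZ^d$}

We fix integers $d\ge2$ and $q\ge2$. Given $\beta>0$ we set $v:=e^\beta-1$. Distances are measured in the $\ell^\infty$ norm, and $V_L(x)$ is the cube of sites within distance $L$ of $x$. The last coordinate of a site is called its height.

The Potts model gives to a coloring $\sigma$ with values in $\{1,\dots,q\}$ the weight $\exp(\beta\sum_{xy}\ind_{\{\sigma_x=\sigma_y\}})$, where the sum runs over edges. Let $\mu^1$ and $\mu^f$ be the infinite volume states with boundary condition $1$ and with free boundary condition, and set
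$$\beta_c:=\inf\{\beta:\ \mu^1(\sigma_0=1)>1/q\}.$$
The transition is of first order if $\mu^1\ne\mu^f$ at $\beta_c$. This is known for large $q$ \cite{KS}, for $d=2$ and $q>4$ \cite{DGHMT}, and for every $q\ge3$ in high dimension \cite{BC}. It is expected whenever $q\ge3$ and $d\ge3$.

Let $\phi^0$ be the infinite volume free random-cluster measure with edge weight $v$ and cluster weight $q$. Coloring its clusters independently and uniformly produces $\mu^f$ (see \cite{Gri}). For $K<L$ we let $\pi(K,L)$ be the $\phi^0$-probability that an open path joins $V_K(0)$ to a site at distance $L$ from $0$. The following known result is our only input about $\beta_c$. We recall its proof in Appendix \ref{noperco}.

\begin{theorema}\label{free}
At $\beta=\beta_c$, $\phi^0$ has almost surely no infinite cluster. Equivalently, $\lim_{L\to\infty}\pi(K,L)=0$ for every $K$.
\end{theorema}

We refer to $\mu^f$ at $\beta_c$ as the disordered phase.

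\subsection{Mixed boundary conditions and surface tensions}

Set
$$B:=\{1,\dots,n\}^{d-1},\qquad \Lambda=\Lambda_{n,M}:=B\times\{-M+1,\dots,M\}.$$
We split the external boundary of $\Lambda$ into $\partial^-$ (heights $\le0$) and $\partial^+$ (heights $\ge1$). Let $E_0$ be the set of edges inside $\Lambda$, and $E_\pm$ the set of edges joining $\Lambda$ to $\partial^\pm$.

For $a,b\in\{1,2,f\}$ we let $Z^{ab}$ be the Potts partition function in $\Lambda$ with color $a$ on $\partial^-$ and color $b$ on $\partial^+$. The symbol $f$ means that the corresponding boundary edges are omitted. The surface tensions are defined in the usual way \cite{DMMR,MMRS}:
\begin{equation}\label{tau}
\begin{split}
\tau_{12}&:=-\lim_{n,M\to\infty}\frac1{n^{d-1}}\log\frac{Z^{12}}{Z^{11}},\\
\tau_{1f}&:=-\lim_{n,M\to\infty}\frac1{n^{d-1}}\log\frac{Z^{1f}}{\sqrt{Z^{11}Z^{ff}}}.
\end{split}
\end{equation}

\begin{proposition}\label{exist}
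For every $\beta>0$ the limits \eqref{tau} exist, and do not depend on the manner in which $n$ and $M$ tend to infinity.
\end{proposition}

This follows from a classical subadditivity argument, given in Appendix \ref{tiling} because we need the freedom in the order of the limits. By reflection $Z^{1f}=Z^{f2}$, so that
\begin{equation}\label{defR}
\tau_{12}-2\tau_{1f}=\lim_{n,M\to\infty}\frac{\log(1/R)}{n^{d-1}},\qquad\text{where}\quad R:=\frac{Z^{12}Z^{ff}}{Z^{1f}Z^{f2}}.
\end{equation}

We now introduce the random-cluster representation. For a set $\omega\subset E_0\cup E_-\cup E_+$ of open edges, let $k(\omega)$ be the number of clusters which do not meet the boundary. Set
$$W(\omega):=v^{|\omega|}q^{k(\omega)},\qquad Z(F):=\sum_{\omega\subset F}W(\omega).$$
Expanding $e^{\beta\ind_{\{\sigma_x=\sigma_y\}}}=1+v\ind_{\{\sigma_x=\sigma_y\}}$ gives
$$Z^{ff}=Z(E_0),\qquad Z^{1f}=Z(E_0\cup E_-),\qquad Z^{f2}=Z(E_0\cup E_+),$$
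$$Z^{11}=Z(E_0\cup E_-\cup E_+),\qquad Z^{12}=\sum_{\omega\in\mathcal D}W(\omega),$$
where $\mathcal D$ is the event that no open path joins $\partial^-$ to $\partial^+$. We let $\bP^{ab}$ be the probability measure associated with each of these sums.

Let $C_1$ and $C_2$ be the sets of sites of $\Lambda$ connected to $\partial^-$ and to $\partial^+$. Under $\bP^{12}$ the Potts configuration $\sigma$ is recovered by giving color $1$ to $C_1$, color $2$ to $C_2$, and independent uniform colors to the other clusters. These two sets are the two ordered phases.

\subsection{Main results}

\begin{theorem}\label{antonov}
For all integers $d\ge2$ and $q\ge2$, at $\beta=\beta_c$ we have
$$\tau_{12}=2\tau_{1f}.$$
\end{theorem}

To locate the wetting layer, we go down a column and stop when we come close to $C_1$. For $z\in B$ and $K\ge0$, let $x_K(z)$ be the highest site of $\Lambda$ in the column $\{z\}\times\bbZ$ which is within distance $K$ of $C_1$. Such a site exists with probability tending to one as $M\to\infty$, and we use an arbitrary convention otherwise. We write $x_K$ for $x_K(z)$ when $z$ is uniform in $B$ and independent of the configuration.

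\begin{theorem}\label{layer}
For all integers $d\ge2$ and $q\ge2$, at $\beta=\beta_c$ the following holds.
\begin{itemize}
\item[(i)] For all $K,r\ge0$,
$$\lim_{n\to\infty}\limsup_{M\to\infty}\ \bP^{12}\big[\mathrm{dist}(x_K,C_2)\le r\big]=0.$$
\item[(ii)] For every function $g$ of finitely many spins,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\limsup_{M\to\infty}\ \Big|\bE^{12}\big[g(\sigma_{x_K+\,\cdot})\big]-\mu^f(g)\Big|=0.$$
\end{itemize}
\end{theorem}

\begin{rem}
With $K=0$, part (i) says that in a typical column the highest point of $C_1$ is at a diverging distance from $C_2$. Part (ii) identifies what lies in between. When the transition is of first order, this is a third phase, different from those imposed by the boundary.
\end{rem}

\begin{rem}
Looking at highest points is only a convenient choice. Lemma \ref{coat} applies to any rule which selects, as a function of $C_1$, sites near $C_1$. It shows for instance that in any fixed horizontal layer, the density of sites within a given distance of both $C_1$ and $C_2$ tends to zero.
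\end{rem}

\subsection{Possible extensions of the results}

Our method gives no rate of divergence. The thickness of the layer is expected to be of order $\log n$ when $d\ge3$, and in the plane the description in \cite{DGO} is much more precise than Theorem \ref{layer}. We do not address the order of the transition or the positivity of $\tau_{1f}$, and neither is needed in the proofs.

We expect the argument to adapt to tilted interfaces. For non-integer $q$ the main obstacle is Theorem \ref{free}, whose proof for $d\ge3$ relies on reflection positivity.

\section{A picture of the wetting mechanism}

In Sections \ref{rewrite}, \ref{prelim} and \ref{local}, $\beta$ is arbitrary. These sections remain valid, with the same proofs, if $E_-$ and $E_+$ are replaced by subsets.

\subsection{Rewriting the partition function to drop the disconnection constraint}\label{rewrite}

The constraint $\mathcal D$ destroys the monotonicity of the random-cluster measure. We remove it by summing over everything that lies outside $C_1$. For $F\subset E_0\cup E_+$ define the penalty
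\begin{equation}\label{defH}
H(F):=\log\frac{Z(E_0\cup E_+)}{Z(E_0)}-\log\frac{Z((E_0\cup E_+)\setminus F)}{Z(E_0\setminus F)}.
\end{equation}
It measures how much the removal of $F$ reduces the benefit of coloring the upper boundary. For $A\subset\Lambda$, let $F_A$ be the set of edges of $E_0\cup E_+$ with an endpoint in $A$. The next lemma is our counterpart of \cite[Lemma 3.1]{La}.

\begin{lemma}\label{represent}
The following holds.
\begin{itemize}
\item[(i)] For every $A\subset\Lambda$,
$$\bP^{12}[C_1=A]=R^{-1}e^{-H(F_A)}\,\bP^{1f}[C_1=A].$$
\item[(ii)] Under $\bP^{12}[\,\cdot\,|\,C_1=A]$, the edges which do not touch $A$ are distributed according to $\bP^{f2}$ on the graph with $F_A$ removed. This remains true if the edges carry different weights.
\item[(iii)] For every $F$ we have $H(F)\ge H(F\cap E_0)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\{C_1=A\}$, the edges between $A$ and $\Lambda\setminus A$ are closed, and so are the edges of $E_-$ which do not touch $A$. On $\mathcal D$ the edges of $E_+$ which touch $A$ are closed too. What remains consists of a configuration inside $A\cup\partial^-$, which must connect every site of $A$ to $\partial^-$, and of an arbitrary configuration on $(E_0\cup E_+)\setminus F_A$.

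Let $u(A)$ be $q^{-|A|}$ times the sum of $v^{|\omega|}$ over the admissible configurations of the first kind. The factor $q^{-|A|}$ compensates for the sites of $A$, which are isolated once $F_A$ is removed. Then
\begin{align*}
Z^{12}\,\bP^{12}[C_1=A]&=u(A)\,Z((E_0\cup E_+)\setminus F_A),\\
Z^{1f}\,\bP^{1f}[C_1=A]&=u(A)\,Z(E_0\setminus F_A).
\end{align*}
The factorization proves (ii), and dividing the two identities gives (i).

For (iii), $Z((E_0\cup E_+)\setminus F)/Z(E_0\setminus F)$ decreases when edges of $E_+$ are added to $F$. It also decreases when edges of $E_0$ are added to $F$, by property (c) of Section \ref{order}.
\end{proof}

Summing (i) over $A$ yields
\begin{equation}\label{Rone}
R=\bE^{1f}\big[e^{-H(F_{C_1})}\big]\le1.
\end{equation}
This recovers the inequality $\tau_{12}\ge2\tau_{1f}$ of \cite{DMMR,Sch}, in the same way as Lacoin's rewriting recovers Chalker's bound on the wetting point. We also get $\bE^{12}[e^{H(F_{C_1})}]\le1/R$, and thus by Jensen's inequality
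\begin{equation}\label{jensen}
\bE^{12}\big[H(F_{C_1})\big]\le\log(1/R).
\end{equation}

\subsection{Identifying the wetting strategy}

By \eqref{Rone}, an order--order interface is an order--disorder interface which is penalized for coming near the other ordered phase, and which receives no reward for it. Its best strategy should be to stay away.

To realize this strategy we cut all the edges which cross the middle plane. The two halves become independent, and $R$ equals $1$. We then restore these edges progressively. If both ordered phases keep away from the plane during the process, it gains the same free energy under all four boundary conditions, and $\log R$ remains small.

That they do keep away is shown in two steps. First, $H(F)$ dominates the amount of order which the upper boundary induces near $F$. Second, when $F$ is the middle plane, $n^{1-d}H(F)$ is an increment of a bounded function of the thickness, so it is small for a well chosen $M$.

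Once Antonov's rule is known, \eqref{jensen} says that $C_1$ itself has a small penalty. The first step, applied now to $F_{C_1}$, shows that there is no order next to $C_1$.

\subsection{Organization of the paper}

Section \ref{prelim} collects correlation inequalities, and Section \ref{local} contains the local lower bound on $H$. Theorem \ref{antonov} is proved in Section \ref{proofA} and Theorem \ref{layer} in Section \ref{proofB}. The two classical statements, Proposition \ref{exist} and Theorem \ref{free}, are proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Order and positive correlation}\label{order}

We allow each edge to have its own weight $v_e\ge0$, with $v^{|\omega|}$ replaced by $\prod_{e\in\omega}v_e$. A weight $0$ amounts to removing the edge. We write $Z^{ab}_{F,t}$ and $\bP^{ab}_{F,t}$ when the edges of $F$ have weight $t$ and the others have weight $v$, and we set $\omega_e:=\ind_{\{e\in\omega\}}$.

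For $ab\ne12$, $\bP^{ab}$ is a random-cluster measure, and it has the following standard properties \cite[Chapters 3 and 4]{Gri}.
\begin{itemize}
\item[(a)] It satisfies the FKG inequality, also after conditioning on the state of any set of edges. It is stochastically increasing in the weights. In particular $\bP^{ff}$ is dominated by $\phi^0$ when all weights are at most $v$.
\item[(b)] Given all the other edges, $e$ is open with probability between $v_e/(v_e+q)$ and $v_e/(v_e+1)$.
\item[(c)] We have $v_e\,\partial_{v_e}\log Z^{ab}=\bE^{ab}[\omega_e]$, and this identity also holds for $ab=12$. For $ab\neq12$ the mixed second derivatives are non-negative by (a). Hence the gain in $\log Z^{ab}$ produced by raising some weights is a non-decreasing function of the other weights.
\item[(d)] Given the set of sites connected to a prescribed set, the edges which do not touch it follow the random-cluster measure on the graph that they form.
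\end{itemize}

\subsection{Propagation of a boundary effect}

For $F\subset E_0$, $s>0$ and $e\in E_0$ set
$$\Delta_s(e):=\bE^{f2}_{F,s}[\omega_e]-\bE^{ff}_{F,s}[\omega_e].$$
The marginal of $\bP^{f2}_{F,s}$ on $E_0$ has a density $\psi$ with respect to $\bP^{ff}_{F,s}$, with
$$\psi(\omega)\ \propto\ \sum_{\omega'\subset E_+}v^{|\omega'|}q^{k(\omega\cup\omega')-k(\omega)}.$$
Here $k(\omega)-k(\omega\cup\omega')$ is the number of clusters of $\omega$ touched by $\omega'$. It decreases when $\omega$ grows, so $\psi$ is increasing. By (a), the two measures can therefore be coupled monotonically on $E_0$. In this coupling they differ at $e$ with probability $\Delta_s(e)\ge0$.

\begin{lemma}\label{propag}
For every $L\ge1$ there exists $C_L=C_L(d,q,\beta)$ such that for all $F\subset E_0$ and $s\in[v/2,v]$, and all edges $e,e'$ of a cube $V_L(x)\subset\Lambda$,
$$\Delta_s(e')\le C_L\,\Delta_s(e).$$
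\end{lemma}

\begin{proof}
All covariances are taken under $\bP^{ff}_{F,s}$, so that $\Delta_s(e)=\Cov(\omega_e,\psi)$. Conditioning on $\omega_{e'}$ gives
$$\Cov(\omega_e,\psi)=\frac{\Cov(\omega_e,\omega_{e'})\,\Cov(\omega_{e'},\psi)}{\mathrm{Var}(\omega_{e'})}+\bE^{ff}_{F,s}\big[\Cov(\omega_e,\psi\,|\,\omega_{e'})\big].$$
All the covariances are non-negative by (a), and the variance is at most one. Hence
\begin{equation}\label{graham}
\Delta_s(e)\ge\Cov(\omega_e,\omega_{e'})\,\Delta_s(e').
\end{equation}

Suppose that $e\ne e'$ are two sides of a unit square contained in $\Lambda$. By (a), $\Cov(\omega_e,\omega_{e'})$ is at least the expectation of the conditional covariance given all the other edges, and this conditional covariance is non-negative.

Consider the event that the two other sides of the square are open, and that all edges touching the square, apart from its sides, are closed. By (b) its probability is bounded from below. On this event the values $(0,0),(1,0),(0,1),(1,1)$ of $(\omega_e,\omega_{e'})$ have weights proportional to
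$$q,\qquad v_e,\qquad v_{e'},\qquad v_ev_{e'}.$$
As $q>1$ and $v_e,v_{e'}\in[v/2,v]$, the conditional covariance is at least a positive constant. Thus \eqref{graham} gives $\Delta_s(e')\le C\Delta_s(e)$.

Any two edges of $V_L(x)$ are linked by a chain of edges of $V_L(x)$, of length bounded in terms of $L$ and $d$, in which consecutive edges are sides of a common unit square. Iterating along the chain proves the lemma.
\end{proof}

\section{A local lower bound on the penalty}\label{local}

The following estimate plays the role of the lower bound in \cite[Lemma 3.2]{La}. Given an event $X$ which depends on the edges of $V_L(0)$, we write $X_x$ for its translate by $x$.

\begin{proposition}\label{penalty}
For every $L\ge1$ there exists $C_L=C_L(d,q,\beta)$ with the following property. Let $F\subset E_0\cup E_+$, $\eta\in(0,v/2]$ and $t\in[0,v-\eta]$. Let $S$ be a set of sites $x$ such that $V_L(x)$ is contained in $\Lambda$ and contains an edge of $F$. Then for every increasing event $X$ which depends on the edges of $V_L(0)$,
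$$\sum_{x\in S}\Big(\bP^{f2}_{F,t}[X_x]-\phi^0[X]\Big)\le\frac{C_L}{\eta}\,H(F).$$
\end{proposition}

\begin{proof}
Replacing $F$ by $F\cap E_0$ increases the left-hand side by (a), and decreases the right-hand side by Lemma \ref{represent} (iii). We may thus assume that $F\subset E_0$. By (c),
$$H(F)=\log\frac{Z^{f2}_{F,v}}{Z^{ff}_{F,v}}-\log\frac{Z^{f2}_{F,0}}{Z^{ff}_{F,0}}=\int_0^v\frac1s\sum_{e\in F}\Delta_s(e)\,\mathrm ds.$$
The integrand is non-negative, so there exists $s\in[v-\eta,v]$ such that
\begin{equation}\label{meanvalue}
\sum_{e\in F}\Delta_s(e)\le\frac v\eta\,H(F).
\end{equation}

For $x\in S$ choose an edge $e_x\in F$ in $V_L(x)$. We use in turn $t\le s$, the monotone coupling, the domination by $\phi^0$ and Lemma \ref{propag}:
\begin{align*}
\bP^{f2}_{F,t}[X_x]\le\bP^{f2}_{F,s}[X_x]&\le\bP^{ff}_{F,s}[X_x]+\sum_{e'\subset V_L(x)}\Delta_s(e')\\
&\le\phi^0[X]+C'_L\,\Delta_s(e_x).
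\end{align*}
A given edge equals $e_x$ for at most $(2L+1)^d$ sites $x$. Summing over $S$ and using \eqref{meanvalue} concludes the proof.
\end{proof}

\section{Proof of Antonov's rule}\label{proofA}

From now on $\beta=\beta_c$. By \eqref{defR} and \eqref{Rone}, it is enough to find one sequence $M=M(n)\to\infty$ along which $\log(1/R)\le o(n^{d-1})$.

We will take $M\le\sqrt n$. Removing an edge changes each $\log Z^{ab}$ by at most $\beta$, as can be seen in the spin representation. Removing all lateral boundary edges therefore changes $\log R$ by $O(Mn^{d-2})=o(n^{d-1})$. In this section we thus assume that $E_-$ and $E_+$ contain only the edges of the bottom face and of the top face.

We let $F$ be the set of the $n^{d-1}$ edges between heights $0$ and $1$, and we drop $F$ from the subscripts.

\subsection{Choosing the thickness}

Let $a_n(j)$ be the logarithm of the ratio of two partition functions on $B\times\{1,\dots,j\}$: in the numerator color $2$ is imposed above the top face, and all other boundary conditions are free. We have $0\le a_n(j)\le\beta n^{d-1}$.

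When $F$ is removed, the lower half of the box cancels in the second ratio of \eqref{defH}. Hence
$$H(F)=a_n(2M)-a_n(M).$$
Let $i_0:=\lfloor\frac14\log_2n\rfloor$. The $i_0$ increments $a_n(2^{i+1})-a_n(2^i)$ with $i_0\le i<2i_0$ have a sum which is at most $\beta n^{d-1}$. We choose $M=2^i$ for the smallest increment. Then $M\to\infty$, $M\le\sqrt n$, and
\begin{equation}\label{smallH}
H(F)\le\beta n^{d-1}/i_0=o(n^{d-1}).
\end{equation}

\subsection{Gluing the two halves}

At $t=0$ each partition function is a product over the two halves, so $Z^{12}_0Z^{ff}_0=Z^{1f}_0Z^{f2}_0$. By the definition of $H$ and by reflection,
$$\log\frac{Z^{f2}_v}{Z^{f2}_0}=\log\frac{Z^{1f}_v}{Z^{1f}_0}=\log\frac{Z^{ff}_v}{Z^{ff}_0}+H(F).$$
Using (c) we obtain
\begin{equation}\label{interp}
\log(1/R)=2H(F)+\int_0^v\frac1t\sum_{e\in F}\Big(\bE^{ff}_t[\omega_e]-\bE^{12}_t[\omega_e]\Big)\,\mathrm dt.
\end{equation}

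Fix integers $1<K<L$. Let $Y_x$ be the event that an open path in $V_L(x)$ joins $V_K(x)$ to a site at distance $L$ from $x$. It is increasing and has $\phi^0$-probability $\pi(K,L)$.

\begin{lemma}\label{glue}
Let $t\in(0,v]$, and let $e\in F$ have lower endpoint $x$, with $V_L(x)\subset\Lambda$. Then
$$\bE^{ff}_t[\omega_e]-\bE^{12}_t[\omega_e]\le\pi(1,K)+\bP^{1f}_t[Y_x]+\bP^{f2}_t[Y_x].$$
\end{lemma}

\begin{proof}
Let $p$ be the probability that $e$ is open for the free random-cluster measure on $V_K(x)$, with weight $t$ on $F$ and $v$ elsewhere.

Under $\bP^{ff}_t$, reveal the set of sites which lie outside $V_{K-1}(x)$ or are connected to such a site. By domination, this set contains an endpoint of $e$ with probability at most $\pi(1,K)$. If it does not, then by (d) the edge $e$ is governed by the free measure on a subgraph of $V_K(x)$, and by (a) it is open with probability at most $p$. Therefore
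$$\bE^{ff}_t[\omega_e]\le p+\pi(1,K).$$

Under $\bP^{12}_t$, reveal $C_1$ and then $C_2$. By Lemma \ref{represent} (ii) and (d), the edges which touch neither set follow the free measure. If both sets avoid $V_K(x)$, then $e$ is open with probability at least $p$. Therefore
$$\bE^{12}_t[\omega_e]\ge p-\bP^{12}_t[C_1\cap V_K(x)\ne\emptyset]-\bP^{12}_t[C_2\cap V_K(x)\ne\emptyset].$$

Given $C_1$, the edges which do not touch it are dominated by $\bP^{f2}_t$, by Lemma \ref{represent} (ii) and (a). If $C_2$ meets $V_K(x)$, these edges realize $Y_x$. The last probability is thus at most $\bP^{f2}_t[Y_x]$. Exchanging the roles of the two boundaries bounds the previous one by $\bP^{1f}_t[Y_x]$.
\end{proof}

\subsection{Proof of Theorem \ref{antonov}}

Fix $\eta\in(0,v/2]$, and take $n$ so large that $M>L+1$. By (b) we have $t^{-1}\bE^{ff}_t[\omega_e]\le1$. The values $t\notin[\eta,v-\eta]$ therefore contribute at most $2\eta n^{d-1}$ to the integral in \eqref{interp}. The edges within distance $L$ of the lateral boundary contribute $O(Ln^{d-2})$.

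For the remaining terms we use Lemma \ref{glue}. Proposition \ref{penalty} gives, for $t\le v-\eta$,
$$\sum_x\bP^{f2}_t[Y_x]\le n^{d-1}\pi(K,L)+\frac{C_L}\eta H(F),$$
where $x$ ranges over the lower endpoints of the remaining edges. The same bound holds for the upper endpoints. By reflection it therefore holds for $\sum_x\bP^{1f}_t[Y_x]$.

Inserting these estimates in \eqref{interp} and using \eqref{smallH}, we obtain
$$\limsup_{n\to\infty}\frac{\log(1/R)}{n^{d-1}}\le2\eta+\frac v\eta\big(\pi(1,K)+2\pi(K,L)\big).$$
We let $L\to\infty$, then $K\to\infty$, and finally $\eta\to0$. By Theorem \ref{free} the right-hand side tends to zero. \qed

\section{The disordered layer}\label{proofB}

We return to the full boundary condition, lateral edges included. Theorem \ref{antonov} and \eqref{defR} give
\begin{equation}\label{eps}
\varepsilon_n:=\limsup_{M\to\infty}\frac{\log(1/R)}{n^{d-1}}\ \xrightarrow[n\to\infty]{}\ 0.
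\end{equation}

\subsection{No order next to the cluster}

Let $\tilde\omega$ be obtained from $\omega$ by closing all the edges which touch $C_1$.

\begin{lemma}\label{coat}
Let $L\ge1$. For each $A\subset\Lambda$, let $S(A)$ be a set of sites $x$ such that $V_L(x)$ is contained in $\Lambda$ and meets $A$. For every increasing event $X$ which depends on the edges of $V_L(0)$,
$$\bE^{12}\Big[\sum_{x\in S(C_1)}\big(\ind_{\{\tilde\omega\in X_x\}}-\phi^0[X]\big)\Big]\le C_L\log(1/R).$$
\end{lemma}

\begin{proof}
By Lemma \ref{represent} (ii), the law of $\tilde\omega$ given $C_1=A$ is $\bP^{f2}_{F_A,0}$. For $x\in S(A)$ the cube $V_L(x)$ contains an edge of $F_A$. Proposition \ref{penalty} with $t=0$ and $\eta=v/2$ bounds the conditional expectation of the sum by a constant times $H(F_A)$. We conclude with \eqref{jensen}.
\end{proof}

\subsection{Proof of Theorem \ref{layer}}

Let $\mathcal G$ be the event that $C_1$ stays at heights $\le M/2$ and meets every column at a height $\ge-M/2$. We first check that for fixed $n$,
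\begin{equation}\label{good}
\lim_{M\to\infty}\bP^{12}[\mathcal G]=1.
\end{equation}
Given all the other spins, a horizontal layer takes a prescribed constant color with probability at least $c(n)>0$. With probability tending to one there is thus a layer of color $2$ at a height in $[1,M/2]$, and $C_1$ lies below it.

Similarly, the number of layers of color $1$ at heights in $[-M/2,0]$ tends to infinity in probability. Given the spins, each of them independently has all its horizontal edges open, including those leading to $\partial^-$, with probability at least $c'(n)>0$. Such a layer is contained in $C_1$, and \eqref{good} follows.

\medskip

Fix $L\ge\max(K,1)$. On $\mathcal G$ and for large $M$, the site $x_K(z)$ is at distance exactly $K$ from $C_1$, since the site above it is at distance larger than $K$. Moreover $V_L(x_K(z))\subset\Lambda$ for all but $O(Ln^{d-2})$ values of $z$.

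We apply Lemma \ref{coat} with $S(C_1)$ equal to the set of these sites on $\mathcal G$, and empty otherwise. Together with \eqref{eps} and \eqref{good}, this shows that for every increasing event $X$ depending on the edges of $V_L(0)$,
\begin{equation}\label{upper}
\limsup_{n\to\infty}\limsup_{M\to\infty}\ \bP^{12}\big[\tilde\omega\in X_{x_K}\big]\le\phi^0[X].
\end{equation}

\medskip

To prove (i), take $L>\max(K,r)$. If $C_2$ meets $V_r(x_K)$ and $V_L(x_K)\subset\Lambda$, then $\tilde\omega$ contains a path from $V_r(x_K)$ to distance $L$ from $x_K$. By \eqref{upper}, the limit superior in (i) is at most $\pi(r,L)$. This tends to zero as $L\to\infty$ by Theorem \ref{free}.

\medskip

To prove (ii), let $X$ be an increasing event depending on the edges of $V_r(0)$, and take $L=K>r$. Outside an event of vanishing probability, $V_{K-1}(x_K)$ is contained in $\Lambda$ and avoids $C_1$. In this cube $\tilde\omega=\omega$, and by Lemma \ref{represent} (ii) and (a) the conditional law given $C_1$ dominates the free measure $\phi^0_{K-1}$ of the cube.

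With \eqref{upper}, we see that as $M\to\infty$ and then $n\to\infty$, all limit points of $\bP^{12}[\omega\in X_{x_K}]$ lie between $\phi^0_{K-1}[X]$ and $\phi^0[X]$. Since $\phi^0_{K-1}$ converges to $\phi^0$ as $K\to\infty$, the probability converges to $\phi^0[X]$ in the iterated limit of (ii). By inclusion--exclusion this extends to all events depending on finitely many edges.

Finally, let $g$ depend on the spins in $V_r(0)$, and let $r'>r$. Suppose that no open path joins $V_r(x_K)$ to distance $r'$ from $x_K$. Then the spins in $V_r(x_K)$ are obtained by coloring independently and uniformly clusters contained in $V_{r'}(x_K)$. The conditional expectation of $g$ is thus a function of the edges of this cube, and it is the same function as under $\phi^0$.

The exceptional event has limiting probability $\pi(r,r')$. The limit superior in (ii) is therefore at most $2\|g\|_\infty\pi(r,r')$, and we let $r'\to\infty$. \qed

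\appendix

\section{Two classical facts}

\subsection{Proof of Proposition \ref{exist}}\label{tiling}

The argument follows the standard scheme for surface tensions, see e.g.\ \cite{MMR}. Set
$$f_1(n,M):=\log\frac{Z^{11}}{Z^{12}},\qquad f_2(n,M):=\log\frac{Z^{11}Z^{ff}}{Z^{1f}Z^{f2}}.$$
Both are non-negative, the second by (c). We claim that for $i=1,2$, $N>n$ and $M'\ge M$,
\begin{equation}\label{subadd}
f_i(N,M')\le\nu f_i(n,M)+2\beta\big(N^{d-1}-\nu n^{d-1}\big),\qquad \nu:=\Big\lfloor\frac N{n+1}\Big\rfloor^{d-1}.
\end{equation}
Divide by $N^{d-1}$, take the limit superior in $(N,M')$, and then the limit inferior in $(n,M)$. This shows that $n^{1-d}f_i(n,M)$ converges, which is the proposition.

\medskip

To prove \eqref{subadd}, place in $\Lambda_{N,M'}$ a family of $\nu$ horizontal translates of $\Lambda_{n,M}$, at mutual distance at least $2$. We call them cells. Let $U_-$ and $U_+$ be the sets of remaining sites of $\Lambda_{N,M'}$ with height $\le0$ and $\ge1$. We remove the $N^{d-1}-\nu n^{d-1}$ edges between $U_-$ and $U_+$, which accounts for the last term in \eqref{subadd}.

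For $i=1$, note that $Z^{12}/Z^{11}=\bP^{11}[\mathcal D]$. A path from $\partial^-$ to $\partial^+$ must now cross some cell from the lower part of its boundary to the upper part. Given the edges which do not touch a cell, those which touch it are dominated by the measure $\bP^{11}$ of that cell. The absence of a crossing is a decreasing event, so $\bP^{11}[\mathcal D]\ge e^{-\nu f_1(n,M)}$.

For $i=2$, let $E'$ be the set of edges with an endpoint in $U_-\cup\partial^-$, and $E''$ the set of edges with an endpoint in $U_+\cup\partial^+$. They are disjoint after the removal. Consider four weight assignments $s_0\le s_1\le s_2\le s_3$ on $E'$:
\begin{itemize}
\item $s_0$ is identically $0$, and $s_2$ is identically $v$;
\item $s_1$ equals $0$ on $E_-$, and $v$ elsewhere;
\item $s_3$ equals $v$ on the edges which touch a cell, and $\lambda\ge v$ elsewhere.
\end{itemize}
Define $t_0,\dots,t_3$ on $E''$ in the same way. Let $\Phi(s,t)$ be the logarithm of $Z^{11}$ with these weights, and with weight $v$ inside the cells. By (c), all the double increments of $\Phi$ are non-negative, so that
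\begin{multline*}
\Phi(s_2,t_2)+\Phi(s_1,t_1)-\Phi(s_2,t_1)-\Phi(s_1,t_2)\\
\le\Phi(s_3,t_3)+\Phi(s_0,t_0)-\Phi(s_3,t_0)-\Phi(s_0,t_3).
\end{multline*}
The left-hand side is $f_2(N,M')$ for the modified graph. As $\lambda\to\infty$, the assignment $s_3$ wires $U_-$ to the boundary, whereas $s_0$ isolates its sites. The same holds for $t_3$, $t_0$ and $U_+$. The cells then decouple and the powers of $\lambda$ and $q$ cancel, so the right-hand side tends to $\nu f_2(n,M)$. \qed

\subsection{Proof of Theorem \ref{free}}\label{noperco}

For $d=2$, $\phi^0$ has no infinite cluster at the self-dual point \cite[Theorem 6.17]{Gri}, and this point is $\beta_c$ \cite{BD}.

For $d\ge3$ we recall the argument used in \cite{ADS} for the Ising model, see also \cite{DC}. Represent the colors by the unit vectors pointing to the vertices of a regular simplex. The free two-point function is then $G_\beta(x):=\phi^0_\beta[0\leftrightarrow x]$.

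For $\beta<\beta_c$ the Gibbs state is unique and $G_\beta(x)\to0$ as $x\to\infty$. The infrared bound \cite{FSS} then states that $G_\beta$ is the Fourier transform of a density on $[-\pi,\pi]^d$ which is at most $C(d,q)/(\beta|k|^2)$. With $V:=V_r(0)$ we get
$$\frac1{|V|^2}\sum_{x,y\in V}G_\beta(x-y)\le\frac C\beta\int_{[-\pi,\pi]^d}\Big|\frac1{|V|}\sum_{x\in V}e^{ik\cdot x}\Big|^2\frac{\mathrm dk}{|k|^2}.$$
The function $\beta\mapsto G_\beta(x)$ is a supremum, over finite boxes, of continuous non-decreasing functions. It is therefore left-continuous, and the inequality holds at $\beta_c$.

The right-hand side tends to zero as $r\to\infty$, by dominated convergence. By the FKG inequality and the uniqueness of the infinite cluster \cite[Theorem 5.99]{Gri}, the left-hand side is at least $\phi^0[0\leftrightarrow\infty]^2$. This probability thus vanishes at $\beta_c$. \qed

\end{document}
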